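\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Cs}{C_{\operatorname{stab}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniform stability and boundary observability for the Helmholtz equation with rapidly jumping periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
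We study the Helmholtz equation at frequency $\omega$ in any dimension $d\geq2$, with bounded measurable coefficients of period $\eps$. On $C^{1,\alpha}$ domains and convex polyhedra, we prove that the stability constant of the impedance problem is bounded independently of $\omega$ and $\eps$ in the whole range $\omega\eps\leq\kappa_0$. The contrast and the geometry of the jumps are arbitrary. If only the wave speed varies, the bound holds in every bounded range of $\omega\eps$ away from finitely many critical values, and near these values the growth is at most polynomial. The proof rests on a substitute for the Rellich identity which does not differentiate the coefficients. It also answers a question going back to J.-L.~Lions: for a H\"older continuous principal part, the wave equation is observable from the boundary, uniformly in $\eps$, up to frequencies of the optimal order $\eps^{-1}$. The previously known order was $\eps^{-1/3}$.
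\end{abstract}

\section{Introduction}

Composites and photonic crystals consist of a very large number of small cells, and their material parameters jump in every cell. Time-harmonic waves in such a medium are modelled by
\begin{subequations}\label{helm}
\begin{align}
-\dv(a_\eps\nabla u)-\Big(\frac{\omega}{c_\eps}\Big)^2u&=f\quad\text{in }\Omega,\label{helma}\\
\partial_\nu u-\ii\omega\beta u&=g\quad\text{on }\Gamma=\partial\Omega.\label{helmb}
\end{align}
\end{subequations}
Here $\Omega\subset\R^d$, $d\geq2$, is a bounded Lipschitz domain with outer normal $\mathbf n$, $a_\eps=a(\cdot/\eps)$, $c_\eps=c(\cdot/\eps)$, and $\partial_\nu u=\mathbf n\cdot a_\eps\nabla u$. The real symmetric matrix $a$ and the wave speed $c$ are measurable and $\Z^d$-periodic, and
\[
0<a_{\min}\leq a\leq a_{\max},\qquad 0<c_{\min}\leq c\leq c_{\max},\qquad 0<\beta_{\min}\leq\beta\leq\beta_{\max}.
\]
We fix $\omega_0>0$ and assume $\omega\geq\omega_0$. We write $\|\cdot\|$ for the $L^2$ norm, with the set as a subscript where needed. The \emph{stability constant} $\Cs=\Cs(\omega,\eps)$ is the smallest number such that all weak solutions of \eqref{helm} satisfy
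\[
\|u\|_{\cH}:=\big(\|\nabla u\|^2+\omega^2\|u\|^2\big)^{1/2}\leq\Cs\big(\|f\|+\|g\|_\Gamma\big).
\]
It enters the resolution conditions and error bounds of finite element and multiscale methods. For constant coefficients, $\Cs=O(1)$ on convex and on smooth domains \cite{Melenk,BSW}. We show that the same bound holds in periodic media, even when the period is comparable to the wavelength.

\paragraph{Known Stability Estimates for Heterogeneous Media.}
Four approaches are relevant here.

a) Rellich multipliers. Testing with $x\cdot\nabla u$ gives $\Cs=O(1)$ under one-sided conditions on the radial derivatives of the coefficients \cite{GPS}. Rapidly oscillating coefficients violate these conditions. Finely layered obstacles which are monotone in one direction are treated in \cite{CFS}, with a polynomial loss in $\omega$.

b) One-dimensional methods. Sauter and Torres \cite{ST} consider two-valued wave speeds on an interval. They bound $\Cs$ by an exponential in $\omega$, independently of the number of jumps. They give a periodic medium with about $\omega$ jumps for which $\Cs=O(1)$, and a periodic medium with one defect for which $\Cs$ grows exponentially. They suggest that such resonant configurations are rare. The present paper starts from the question of when media with this many jumps are well behaved in higher dimensions.

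c) Homogenization. At fixed $\omega$, comparison with the homogenized equation gives bounds which are uniform in $\eps$; see \cite{CFK} for a recent treatment. A global comparison of this kind cannot reach $\omega\sim\eps^{-1}$, because dispersion produces phase errors of order $\eps^2\omega^3$.

d) Bloch waves. In the full space, G\'erard and Nier \cite{GN} prove a positive commutator estimate outside a discrete set of thresholds. Their conjugate operator is nonlocal, so it does not produce a boundary identity on a bounded domain.

\paragraph{Boundary Observation in Periodic Media.}
The lack of a Rellich identity is also the obstacle in a problem of Lions \cite{Lions}. He asked whether the wave equation with rapidly oscillating coefficients can be controlled from the boundary uniformly in $\eps$. Avellaneda, Bardos and Rauch \cite{ABR} showed that this can fail at frequencies of order $\eps^{-1}$. The question is therefore which frequencies can be controlled.

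In one dimension, all frequencies below a small multiple of $\eps^{-1}$ can be controlled \cite{Castro,CZ}. Lebeau \cite{Lebeau} reached this range in higher dimensions for interior observation, with a smooth oscillating density and a non-oscillating principal part. For boundary observation and $d\geq2$, the best results known to us are the following two, both for Lipschitz continuous $a$ and $c=1$. Lin and Shen \cite{LS} prove uniform observability for $\omega\lesssim\eps^{-1/3}$. Kenig, Lin and Shen \cite{KLS} prove two-sided bounds for the boundary flux of a single Dirichlet eigenfunction for $\omega\lesssim\eps^{-1/2}$. We obtain both statements for $\omega\leq\kappa_0\eps^{-1}$.

\paragraph{Outline of the Paper.}
The results are stated in Section \ref{sec:results}. The central one is the inequality
\begin{equation}\label{main}
\|u\|_{\cH}\leq C\big(\|f\|+\|\partial_\nu u\|_\Gamma+\omega\|u\|_\Gamma\big)
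\end{equation}
for solutions of \eqref{helma}, with no boundary condition imposed. In Section \ref{sec:reduction} we extend $u$ by zero and use Bloch waves to pass to finitely many systems with constant coefficients. A commutator argument as in \cite{GN} then bounds $u$ by the data and by the size of $u$ within a few wavelengths of $\Gamma$.

The main step, in Section \ref{sec:layer}, is to bound this boundary layer by the Cauchy data with no loss in $\omega$. Near a flat boundary we factor the dispersion relation by the Weierstrass preparation theorem. To each factor we apply a Carleman estimate with a polynomial weight. Factorization of this kind goes back to the Cauchy problem for operators with constant coefficients \cite{Nirenberg}. Polynomial weights are mild enough for the nonlocal Bloch projections, and strong enough to absorb the curvature of $\Gamma$.

Section \ref{sec:dirichlet} treats the Dirichlet problem and the wave equation. The proof that critical frequencies are rare is given in Section \ref{sec:regular}.

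\section{High-Frequency Helmholtz Equations with Periodic Coefficients}\label{sec:results}

\subsection{Regular Frequencies}

Put $\rho=c^{-2}$ and $\T^d=\R^d/\Z^d$. For $k\in\R^d$, let $L(k)$ be the self-adjoint operator in $L^2(\T^d,\rho\,dy)$ given by the form
\[
b_k(\phi)=\int_{\T^d}a(\nabla+\ii k)\phi\cdot\overline{(\nabla+\ii k)\phi}.
\]
Its eigenvalues $\lambda_1(k)\leq\lambda_2(k)\leq\dots$ are the Bloch eigenvalues; see \cite{Kuchment} for the standard theory. The frequency on the scale of a cell is $\kappa=\omega\eps$. The corresponding Fermi surface is
\[
\cF_\kappa=\{k\in\R^d:\kappa^2\text{ is an eigenvalue of }L(k)\}.
\]
We call $\kappa>0$ \emph{regular} if the following conditions hold.
\begin{enumerate}
\item[(R1)] $\cF_\kappa$ contains no straight line.
\item[(R2)] For every $k\in\cF_\kappa$ there is $\theta\in\R^d$ such that $\theta\cdot\nabla_kb_k(\phi)>0$ for all nonzero $\phi\in\ker(L(k)-\kappa^2)$.
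\end{enumerate}
At a simple eigenvalue, (R2) says that the group velocity is not zero. By convention, $\kappa=0$ satisfies both conditions and is regular.

\begin{proposition}\label{prop:regular}
\begin{enumerate}
\item[(i)] In each bounded interval, (R2) fails for at most finitely many $\kappa$.
\item[(ii)] (R1) holds for $\kappa<\pi c_{\min}\sqrt{a_{\min}}$. If $a=I$, it holds for all $\kappa$.
\end{enumerate}
\end{proposition}

\subsection{Growth of the Stability Constant}

A bounded Lipschitz domain is \emph{admissible} if it is the intersection of finitely many bounded $C^{1,\alpha}$ domains, for some $\alpha\in(0,1]$. All bounded $C^{1,\alpha}$ domains and all convex polyhedra are admissible.

\begin{theorem}\label{thm:main}
Let $\Omega$ be admissible and let $K\subset[0,\infty)$ be a compact set of regular values. There are $C,\delta>0$ with the following property. If $\omega\geq\omega_0$, $\eps>0$ and $\dist(\omega\eps,K)\leq\delta$, then \eqref{main} holds for every solution $u\in H^1(\Omega)$ of \eqref{helma} with $f\in L^2(\Omega)$ and $\partial_\nu u\in L^2(\Gamma)$. For these $\omega$ and $\eps$, problem \eqref{helm} is well posed and
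\[
\Cs(\omega,\eps)\leq C.
\]
\end{theorem}

The choice $K=\{0\}$ is allowed for every medium and gives the range $\omega_0\leq\omega\leq\delta/\eps$. The next result covers the remaining frequencies and shows that the bound has the correct order.

\begin{theorem}\label{thm:critical}
Let $\Omega$ be any bounded Lipschitz domain.
\begin{enumerate}
\item[(i)] Suppose that (R1) holds on a compact set $K\subset[0,\infty)$. Then there are $C,N$ such that \eqref{helm} is well posed and $\Cs\leq C\omega^N$ whenever $\omega\geq\omega_0$ and $\omega\eps\in K$. For $a=I$ this applies to every interval $K=[0,\kappa_1]$.
\item[(ii)] Let $(\lambda(k),\phi(k))$ be a smooth branch of eigenpairs of $L(k)$ near $k_0$, with $\lambda(k_0)=\kappa^2>0$. Then $\Cs(\omega,\kappa/\omega)\geq C^{-1}$ for large $\omega$. If $\nabla\lambda(k_0)=0$, then $\Cs(\omega,\kappa/\omega)\geq C^{-1}\omega$ for large $\omega$.
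\end{enumerate}
\end{theorem}

\subsection{Uniform Boundary Observability}

Fix $x_0\in\R^d$ and let $\Gamma_+=\{x\in\Gamma:(x-x_0)\cdot\mathbf n>0\}$. Let $\Gamma_0\subset\Gamma$ be a relatively open set containing $\overline{\Gamma_+}$.

\begin{theorem}\label{thm:dirichlet}
Let $\Omega$ be of class $C^{1,1}$ and let $a$ be H\"older continuous; $c$ is only measurable. There are $C,\kappa_0>0$ such that, for $\omega_0\leq\omega\leq\kappa_0/\eps$, every solution $u\in H^1_0(\Omega)$ of \eqref{helma} with $f\in L^2(\Omega)$ satisfies
\begin{align}
\|\partial_\nu u\|_\Gamma&\leq C\big(\|u\|_{\cH}+\|f\|\big),\label{direct}\\
\|u\|_{\cH}&\leq C\big(\|\partial_\nu u\|_{\Gamma_0}+\|f\|\big).\label{inverse}
\end{align}
In particular, $L^2$-normalized Dirichlet eigenfunctions with frequency $\omega$ in this range satisfy $C^{-1}\omega\leq\|\partial_\nu u\|_{\Gamma_0}\leq\|\partial_\nu u\|_\Gamma\leq C\omega$.
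\end{theorem}

Let $\omega_j^2$ be the Dirichlet eigenvalues of $-c_\eps^2\dv a_\eps\nabla$ in $\Omega$. Let $V_\eps(K)$ be the span of the eigenfunctions with $\eps\omega_j\in K$.

\begin{corollary}\label{cor:wave}
Let $\Omega$ and $a$ be as in Theorem \ref{thm:dirichlet}, and let $0<\eps\leq1$. Consider solutions of $c_\eps^{-2}y_{tt}=\dv(a_\eps\nabla y)$ with values in $V_\eps(K)$, and put $\mathcal E=\|\nabla y(0)\|^2+\|y_t(0)\|^2$.
\begin{enumerate}
\item[(i)] There are $\kappa_1,T,C>0$, independent of $\eps$, such that for $K=[0,\kappa_1]$
\[
C^{-1}\mathcal E\leq\int_0^T\|\partial_\nu y\|_{\Gamma_0}^2\,dt\leq\int_0^T\|\partial_\nu y\|_{\Gamma}^2\,dt\leq C\mathcal E.
\]
\item[(ii)] For every compact set $K$ of regular values there are $T,C>0$, independent of $\eps$, such that $\mathcal E\leq C\int_0^T\|\partial_\nu y\|_\Gamma^2\,dt$.
\end{enumerate}
\end{corollary}

By the usual duality \cite{Lions,LS}, the component of a wave in $V_\eps(K)$ can therefore be brought to rest by Dirichlet controls whose cost is bounded uniformly in $\eps$.

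\section{Reduction to Systems with Constant Coefficients}\label{sec:reduction}

\subsection{Scaling and Quasi-Local Operators}

Dividing $a$ and $\rho$ by the same constant does not change $L(k)$, so we assume $\int_{\T^d}\rho=1$. Since $K$ is compact, it suffices to fix $\kappa_*\in K$ and to consider $\kappa=\omega\eps>0$ in a small neighbourhood of $\kappa_*$. All constants below are independent of such $\kappa$ and of $\omega\geq\omega_0$.

We dilate space by the factor $\omega$ and put
\[
\cO=\omega\Omega,\qquad\Sigma=\partial\cO,\qquad w=1+\dist(\cdot,\Sigma),\qquad L=-\rho_\kappa^{-1}\dv a_\kappa\nabla .
\]
We keep the letter $u$ for $u(\cdot/\omega)$ and write $f$ for $\omega^{-2}\rho_\kappa^{-1}f(\cdot/\omega)$. Then \eqref{helma} becomes
\begin{equation}\label{scaled}
(L-1)u=f\quad\text{in }\cO,\qquad h:=\mathbf n\cdot a_\kappa\nabla u\quad\text{on }\Sigma .
\end{equation}
Testing with $u$ gives $\|\nabla u\|\leq C(\|u\|+\|f\|+\|h\|_\Sigma+\|u\|_\Sigma)$. Hence \eqref{main} follows from
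\begin{equation}\label{mainscaled}
\|u\|\leq C\big(\omega\|f\|+\omega^{1/2}\|h\|_\Sigma+\omega^{1/2}\|u\|_\Sigma\big).
\end{equation}

From now on $L$ denotes the self-adjoint operator in $L^2(\R^d,\rho_\kappa dx)$. The scalar product of this space is $(\cdot,\cdot)_\rho$. We set
\[
R=(L+1)^{-1},\qquad P=(L-1)R=I-2R,\qquad D=-\ii\nabla .
\]
The Dirichlet resolvent $R_{\cO}$ restricts a function to $\cO$, solves the Dirichlet problem for $L+1$, and extends the solution by zero.

Let $1_i$, $i\in\Z^d$, be the indicator functions of the unit lattice cubes. An operator $A$, depending on parameters, is \emph{quasi-local} if its \emph{blocks} $1_iA1_l$ satisfy
\[
\|1_iA1_l\|\leq C_N(1+|i-l|)^{-N}\qquad\text{for all }N,
\]
uniformly in the parameters. We use the following standard facts, which are recalled in the appendix.
\begin{enumerate}
\item[(Q1)] $A$ is quasi-local if and only if $A$ and all its iterated commutators with the coordinates are uniformly bounded. Products, adjoints and uniformly bounded inverses of quasi-local operators are quasi-local. So are Fourier multipliers whose symbols have bounded derivatives of all orders.
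\item[(Q2)] Let $\mu=1+\dist(\cdot,Y)$ for a nonempty set $Y$, and let $p\in\R$. If $A$ is quasi-local, then $\mu^pA\mu^{-p}$ is bounded, uniformly in $Y$. Its norm tends to zero if in addition $\sup_{i,l}\|1_iA1_l\|\to0$.
\item[(Q3)] $R$, $\nabla R$, $R_{\cO}$ and $\nabla R_{\cO}$ are quasi-local. If $\psi$ vanishes outside $\cO$, then $\|w^N(R-R_{\cO})\psi\|_{H^1}\leq C_{N,p}\|w^{-p}\psi\|$ for all $N,p\geq0$.
\end{enumerate}

\subsection{Bloch Charts}

\begin{lemma}\label{lem:charts}
Let $\kappa_*\geq0$ satisfy (R1). There are finitely many \emph{charts} $(J,\chi,M)$ with the following properties for $\kappa$ near $\kappa_*$.
\begin{enumerate}
\item[(i)] $\chi\in C_c^\infty(\R^d)$, and $M_\kappa(\xi)$ is a Hermitian $r\times r$ matrix which is real analytic near $\{\kappa_*\}\times\supp\chi$. The operator $J:L^2(\R^d)^r\to L^2(\R^d,\rho_\kappa dx)$ is quasi-local. The Fourier transform of $J^*v$ is supported in $\supp\chi$, and $J^*P=M_\kappa(D)J^*$.
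\item[(ii)] $S:=P^2+\sum JJ^*\geq C^{-1}$, where the sum runs over the charts.
\item[(iii)] $\det M_{\kappa_*}$ does not vanish identically on any line segment.
\item[(iv)] If $\kappa_*$ also satisfies (R2), each chart has a vector $\theta$ with $\theta\cdot\nabla M_\kappa\geq C^{-1}$ on $\supp\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\kappa_*>0$. Take $k_0\in\cF_{\kappa_*}$, put $\xi_0=k_0/\kappa_*$, and let $r$ be the multiplicity of $\kappa_*^2$. For $k$ near $k_0$, consider the spectral subspace of $L(k)$ for a small fixed interval around $\kappa_*^2$. By analytic perturbation theory \cite{Kato}, it has an orthonormal basis $\Phi(\cdot,k)=(\phi_1,\dots,\phi_r)$ which is real analytic in $k$. Thus $L(k)\Phi=\Phi\Lambda(k)$ with an analytic Hermitian matrix $\Lambda$. Since $\Lambda(k_0)$ is scalar, $\theta\cdot\nabla\Lambda(k_0)$ is the matrix of the form $\theta\cdot\nabla_kb_k$ on the eigenspace. Put
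\[
\Lambda_\kappa(\xi)=\kappa^{-2}\Lambda(\kappa\xi).
\]

If $\kappa_*=0$, we take $r=1$ and $\Lambda=\lambda_1$. This eigenvalue is simple and analytic near $k=0$, with a normalized eigenfunction $\Phi$ such that $\Phi(\cdot,0)=1$. Moreover $\lambda_1(k)=\hat ak\cdot k+O(|k|^3)$, where $\hat a>0$ is the homogenized matrix \cite{CV}. Hence $\Lambda_\kappa$ is analytic through $\kappa=0$, with $\Lambda_0(\xi)=\hat a\xi\cdot\xi$. We take $\xi_0$ on the ellipsoid $\Lambda_0=1$, and $\theta=\xi_0$.

In both cases let $\chi$ be a real cut-off with small support which equals $1$ near $\xi_0$. Define $M_\kappa=(\Lambda_\kappa-I)(\Lambda_\kappa+I)^{-1}$ and
\begin{equation}\label{defJ}
JU(x)=(2\pi)^{-d/2}\int e^{\ii x\cdot\xi}\,\Phi(x/\kappa,\kappa\xi)\chi(\xi)\hat U(\xi)\,d\xi .
\end{equation}
By the Plancherel formula for the Bloch transform, an operator of this form is bounded by the supremum over $\xi$ of the $L^2(\T^d,\rho\,dy)$ norm of its amplitude. Commutation with $x_j$ applies $\ii\partial_{\xi_j}$ to the amplitude. So $J$ is quasi-local. Since $LJ=J\Lambda_\kappa(D)$, we obtain (i).

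On the fibre $k=\kappa\xi$, the operator $JJ^*$ is $\chi(\xi)^2$ times the spectral projection onto the span of $\Phi$. Choose finitely many charts so that the interiors of the sets $\{\chi=1\}$ cover $\kappa_*^{-1}(\cF_{\kappa_*}\cap[-\pi,\pi]^d)$, or the ellipsoid if $\kappa_*=0$. Then, for some $\eta>0$ and all $\kappa$ near $\kappa_*$, we have $\sum JJ^*\geq1$ on the spectral subspace $|L-1|\leq\eta$. For $\kappa_*>0$ this follows from the continuity of the Bloch eigenvalues. For $\kappa_*=0$ one also uses $\lambda_1(k)\geq C^{-1}|k|^2$ and $\lambda_2(k)\geq C^{-1}$ on $[-\pi,\pi]^d$. Since each $JJ^*$ commutes with $L$, (ii) follows.

If $\cF_{\kappa_*}$ contains a segment, the analytic Fredholm theorem shows that it contains the whole line. An ellipsoid contains no segment. This proves (iii). Finally, $\nabla M_\kappa=\frac12\nabla\Lambda_\kappa$ at $(\kappa_*,\xi_0)$. So (iv) holds if the supports are chosen small enough.
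\end{proof}

Symbols which are defined only near $\supp\chi$ are understood to be cut off smoothly outside a neighbourhood of this set.

\subsection{Extension by Zero}

\begin{lemma}\label{lem:extension}
Let $\Omega$ be Lipschitz and let $u\in H^1(\cO)$ satisfy \eqref{scaled} with $h\in L^2(\Sigma)$. Let $v$ be the extension of $u$ by zero, and extend $f$ by zero. Then $Pv=Rf+G$, where
\begin{equation}\label{estG}
\|w^pG\|\leq C_p\big(\|f\|+\|h\|_\Sigma+s^{-1/2}\|u\|_\Sigma+s^\gamma\|w^{-p}v\|\big)
\end{equation}
for all $p\geq0$ and $0<s\leq s_0$. The constants $\gamma,s_0>0$ do not depend on $p$.
\end{lemma}

\begin{proof}
Let $\psi\in L^2(\R^d)$ and $\phi=R\psi$. The weak form of \eqref{scaled} gives
\begin{equation}\label{green}
(G,\psi)_\rho=\int_\Sigma h\bar\phi+\int_{\cO}\big(\rho_\kappa u\,\overline{L\phi}-a_\kappa\nabla u\cdot\nabla\bar\phi\big).
\end{equation}
The last integral vanishes if $u$ is replaced by an element of $H^1_0(\cO)$. We may therefore replace $u$ in it by $\eta u$, where $\eta=(1-\dist(\cdot,\Sigma)/s)_+$. Write $\cO_s=\{x\in\cO:\dist(x,\Sigma)<s\}$. Integration along lines transversal to $\Sigma$ gives, for $s\leq s_0$,
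\[
s^{-1}\|\eta u\|+\|\nabla(\eta u)\|\leq C\big(s^{-1/2}\|u\|_\Sigma+\|\nabla u\|_{\cO_1}\big).
\]
By (Q2), (Q3) and the trace inequality, $\|\phi\|_\Sigma+\|L\phi\|_{\cO_1}\leq C_p\|w^{-p}\psi\|$.

Meyers' interior estimate \cite{Meyers} provides $q>2$, independent of $\kappa$, such that
\[
\|\nabla\phi\|_{L^q(Q)}\leq C(\|\phi\|_{3Q}+\|\psi\|_{3Q})
\]
for every unit cube $Q$. We have $|Q\cap\cO_s|\leq Cs$. H\"older's inequality and summation over the cubes give $\|\nabla\phi\|_{\cO_s}\leq C_ps^\gamma\|w^{-p}\psi\|$, with $\gamma=\frac12-\frac1q$. By duality,
\[
\|w^pG\|\leq C_p\big(\|h\|_\Sigma+s^{-1/2}\|u\|_\Sigma+s^\gamma\|\nabla u\|_{\cO_1}\big).
\]
It remains to insert the Caccioppoli inequality
\[
\|\nabla u\|_{\cO_1}^2\leq C\big(\|u\|_{\cO_2}^2+\|f\|^2+\|h\|_\Sigma\|u\|_\Sigma\big).\qedhere
\]
\end{proof}

\section{Estimate of the Boundary Layer}\label{sec:layer}

In the next two lemmas we assume only that $\kappa_*$ satisfies (R1). We write $\langle t\rangle=1+|t|$.

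\subsection{Flat Boundaries}

\begin{lemma}\label{lem:flat}
There is an integer $m\geq1$ with the following property for $\kappa$ near $\kappa_*$. Let $t=x\cdot n-t_0$, where $|n|=1$ and $t_0\in\R$. If $v\in L^2(\R^d)$ vanishes for $t<0$, then
\[
\|\langle t\rangle^{-p-m}v\|\leq C_p\|\langle t\rangle^{-p}Pv\|\qquad\text{for all }p\geq1.
\]
The constant does not depend on $n$ and $t_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: first-order factors.} Let $y\in H^1(\R)$ be a function of $\mu$ which vanishes for $\mu\leq1$, and let $z\in\mathbb C$. Put $Y=\mu^{-p}e^{-\ii\mu\operatorname{Im}z}y$. Expanding the square and integrating the cross term by parts, we find
\begin{equation}\label{carleman}
\|\mu^{-p}(y'-zy)\|^2=\|Y'+(p/\mu-\operatorname{Re}z)Y\|^2\geq p\|Y/\mu\|^2\geq\|\mu^{-p-1}y\|^2.
\end{equation}
This holds for every $z$.

\emph{Step 2: factorization.} Fix a chart, a unit vector $n_0$ and a point $\xi_1\in\supp\chi$. Write $\xi=\xi'+\tau n$ with $\tau=\xi\cdot n$. By Lemma \ref{lem:charts}(iii), the Weierstrass preparation theorem applies in the variable $\tau$, with parameters $(\xi',n,\kappa)$. Near $(\xi_1,n_0,\kappa_*)$ it gives
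\[
\det M_\kappa(\xi)=e(\xi,n,\kappa)\,Q(\tau;\xi',n,\kappa).
\]
Here $e$ is analytic and nonzero, and $Q$ is a monic polynomial in $\tau$ with analytic coefficients.

Cover $\supp\chi$ by finitely many such neighbourhoods and take a subordinate partition of unity $\chi_l$. Then cover the unit sphere by finitely many of the resulting neighbourhoods of the vectors $n_0$. Let $m\geq1$ bound the degrees of all the polynomials which occur. The functions $U_l=\chi_l(D)J^*v$ have sum $J^*v$. By Cramer's rule they satisfy
\[
Q_l(D)U_l=A_lPv,\qquad A_l=(\chi_le_l^{-1}\operatorname{adj}M_\kappa)(D)J^*,
\]
and $A_l$ is quasi-local.

\emph{Step 3: the support condition.} The function $U_l$ need not vanish for $t<0$, but its tail is small. Let $H\geq1$. If $t(x)\leq-H$ and $t(x')\geq0$, then $|x-x'|\geq H+t(x')$. So every quasi-local $A$ satisfies
\begin{equation}\label{tail}
\|Av\|_{\{t\leq-H\}}\leq C_{N,p}H^{-N}\|\langle t\rangle^{-p-m}v\|\qquad\text{for all }N.
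\end{equation}
Let $\zeta(t)$ be a translate of a fixed smooth function, with $\zeta=0$ for $t\leq-H-1$ and $\zeta=1$ for $t\geq-H$. Put $\mu=t+H+2$. Take the Fourier transform in the variables orthogonal to $n$. For each $\xi'$, split $Q_l$ into linear factors and apply \eqref{carleman} to one factor after the other. This gives
\[
\|\mu^{-p-m}\zeta U_l\|\leq\|\mu^{-p}\zeta A_lPv\|+\|[Q_l(D),\zeta]U_l\|.
\]
The commutator is a finite sum of terms $\zeta^{(j)}Av$ with $j\geq1$ and $A$ quasi-local. So \eqref{tail} applies to it, and also to $(1-\zeta)U_l$. On $\supp\zeta$, the ratio $\mu/\langle t\rangle$ lies between $(H+2)^{-1}$ and $H+2$. Taking $N=p+m+1$ and using (Q2), we obtain
\[
\|\langle t\rangle^{-p-m}U_l\|\leq C_pH^{2p+m}\|\langle t\rangle^{-p}Pv\|+C_pH^{-1}\|\langle t\rangle^{-p-m}v\|.
\]
Finally, $v=S^{-1}(P^2v+\sum JJ^*v)$, and $S^{-1}$ is quasi-local by Lemma \ref{lem:charts}(ii) and (Q1). Hence the same bound holds with $v$ in place of $U_l$. We fix $H$ large and absorb the last term.
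\end{proof}

\subsection{Curved Boundaries}

\begin{lemma}\label{lem:curved}
Let $\Omega$ be admissible. There is $p\geq1$ such that every $v\in L^2(\R^d)$ which vanishes outside $\cO$ satisfies
\begin{equation}\label{layer}
\|w^{-p}v\|\leq C\big(\|Pv\|+\omega^{-1}\|v\|\big).
\end{equation}
\end{lemma}

\begin{proof}
If $\Omega=\bigcap\Omega_i$, then $v$ vanishes outside each $\omega\Omega_i$, and the corresponding weights satisfy $w^{-p}\leq\sum w_i^{-p}$. So we may assume that $\Omega$ is of class $C^{1,\alpha}$. We may also assume that $\omega$ is large, since \eqref{layer} is trivial otherwise.

Put $\ell=\omega^{\alpha/(1+\alpha)}$ and choose a maximal $\ell/2$-separated set of points $x_j\in\Sigma$. Let $\varphi_j$ be cut-offs supported in $B(x_j,2\ell)$, equal to $1$ on $B(x_j,\ell)$, with $|\nabla\varphi_j|\leq C/\ell$. Their supports have bounded overlap. In $B(x_j,4\ell)$, the surface $\Sigma$ stays within distance $C\ell^{1+\alpha}\omega^{-\alpha}=C$ of its tangent plane at $x_j$. Shift this plane outwards by a constant, and let $t_j$ be the signed distance to the shifted plane. Then $\varphi_jv$ vanishes for $t_j<0$, and $\langle t_j\rangle$ is comparable to $w$ on $\supp\varphi_j$. For $q\geq1$, Lemma \ref{lem:flat} gives
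\begin{equation}\label{patch}
\|w^{-q-m}\varphi_jv\|\leq C\|\varphi_jPv\|+C\|\langle t_j\rangle^{-q}[P,\varphi_j]v\|.
\end{equation}

The block $1_i[P,\varphi_j]1_l$ has norm at most $C_N\ell^{-1}(1+|i-l|)^{-N}$. It vanishes unless one of the two cubes meets $\supp\varphi_j$. For given $i$ and $l$, this happens for a bounded number of indices $j$. For these $j$ we have $\langle t_j\rangle^{-1}\leq C(1+|i-l|)^2w(l)^{-1}$ on the cube $i$. Schur's test therefore yields
\[
\sum_j\|\langle t_j\rangle^{-q}[P,\varphi_j]v\|^2\leq C\ell^{-2}\|w^{-q}v\|^2.
\]
The balls $B(x_j,\ell)$ cover the $\ell/2$-neighbourhood of $\Sigma$. Summing the squares of \eqref{patch}, we get
\[
\|w^{-q-m}v\|\leq C\big(\|Pv\|+\ell^{-1}\|w^{-q}v\|+\ell^{-q-m}\|v\|\big).
\]
By distinguishing the cases $w^m\leq\ell^{1/2}$ and $w^m>\ell^{1/2}$, we see that
\[
\ell^{-1}w^{-q}\leq\ell^{-1/2}w^{-q-m}+\ell^{-q/(2m)}.
\]
Take $q=2m(1+\alpha)/\alpha$, so that $\ell^{-q/(2m)}=\omega^{-1}$. For large $\omega$ the term with $\ell^{-1/2}$ can be absorbed. This proves \eqref{layer} with $p=q+m$.
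\end{proof}

\subsection{The Regular Case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v$ and $G$ be as in Lemma \ref{lem:extension}, and let $p$ be as in Lemma \ref{lem:curved}. Put $\mathcal G=\|w^pG\|$. For each chart, $U=J^*v$ satisfies $M_\kappa(D)U=J^*(Rf+G)$. Since $\ii[M_\kappa(D),\theta\cdot x]=(\theta\cdot\nabla M_\kappa)(D)$, Lemma \ref{lem:charts}(iv) gives
\[
\|U\|^2\leq C\,\big|\big((\theta\cdot x)U,\,J^*(Rf+G)\big)\big|.
\]
We have $(\theta\cdot x)U=J^*((\theta\cdot x)v)+[\theta\cdot x,J^*]v$, and $|x|\leq C\omega$ on $\supp v$. By (Q2),
\[
\|U\|^2\leq C\omega\big(\|v\|\|f\|+\|w^{-p}v\|\,\mathcal G\big).
\]
We sum over the charts and use Lemma \ref{lem:charts}(ii), the estimate \eqref{layer}, and $\|Pv\|\leq C\|f\|+\mathcal G$. The result is
\[
\|v\|^2\leq C\omega\|v\|\|f\|+C\omega\,\mathcal G\big(\|f\|+\mathcal G+\omega^{-1}\|v\|\big)+C(\|f\|+\mathcal G)^2.
\]
Young's inequality and a second application of \eqref{layer} give
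\[
\|v\|\leq C\big(\omega\|f\|+\omega^{1/2}\mathcal G\big),\qquad\|w^{-p}v\|\leq C(\|f\|+\mathcal G).
\]
Insert the second bound into \eqref{estG} and fix $s$ small. Then $\mathcal G\leq C(\|f\|+\|h\|_\Sigma+\|u\|_\Sigma)$. The first bound now yields \eqref{mainscaled}, and \eqref{main} is proved.

We return to the original variables and let $u$ solve \eqref{helm}. Testing with $u$ and taking the imaginary part gives $\omega\beta_{\min}\|u\|_\Gamma^2\leq\|f\|\|u\|+\|g\|_\Gamma\|u\|_\Gamma$. Together with \eqref{helmb}, this implies
\begin{equation}\label{flux}
\|\partial_\nu u\|_\Gamma^2+\omega^2\|u\|_\Gamma^2\leq C\big(\|f\|\|u\|_{\cH}+\|g\|_\Gamma^2\big).
\end{equation}
Combining \eqref{main} and \eqref{flux}, we obtain $\|u\|_{\cH}\leq C(\|f\|+\|g\|_\Gamma)$. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{The Critical Case}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
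(i) The set $\cO$ lies in a slab $0\leq t\leq C\omega$. Lemma \ref{lem:flat} with $p=1$ gives $\|v\|\leq C\omega^{m+1}\|Pv\|$. We use \eqref{estG} with $p=0$, and take for $s^\gamma$ a small multiple of $\omega^{-m-1}$. This proves \eqref{main} with a constant which is polynomial in $\omega$. We conclude by \eqref{flux} as before.

(ii) Normalize $\phi(k)$ and define $J$ by \eqref{defJ}, with $\Phi=\phi$ and $\xi_0=k_0/\kappa$. Let $U=e^{\ii x\cdot\xi_0}\varphi(x/\omega)$, where $0\neq\varphi\in C_c^\infty(\Omega)$. By Plancherel's formula, for large $\omega$,
\[
\|JU\|\geq C^{-1}\|U\|,\qquad\|(L-1)JU\|\leq C\omega^{-j}\|U\|.
\]
Here $j=1$ in general, and $j=2$ if $\nabla\lambda(k_0)=0$.

Let $\zeta\in C_c^\infty(\Omega)$ equal $1$ near $\supp\varphi$, and put $u_1=\zeta(\cdot/\omega)JU$. Both $J$ and $\nabla J=\nabla R\,(L+1)J$ are quasi-local. Hence
\[
(L-1)u_1=\zeta(\cdot/\omega)(L-1)JU+F,
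\]
where $F$ is $O(\omega^{-N})$ in the dual of $H^1(\cO)$, for every $N$. Let $z$ solve the coercive problem $(L+1)z=F$ in $\cO$ with the scaled homogeneous impedance condition. Then $\|z\|_{H^1}=O(\omega^{-N})$. The function $u=u_1-z$ satisfies the homogeneous impedance condition and $\|(L-1)u\|_{\cO}\leq C\omega^{-j}\|u\|$. In the original variables this gives $\Cs\geq C^{-1}\omega^{j-1}$.
\end{proof}

\subsection{Remarks on the Stability Estimate}

\begin{enumerate}
\item The proof does not use the unique continuation principle, which can fail for rough $a$ if $d\geq3$. Well-posedness is part of the conclusion.
\item Periodicity is essential for the polynomial bound. The exponentially unstable medium in \cite{ST} differs from a periodic one only in the width of a single layer.
\item We do not treat the regime $\omega\eps\to\infty$. For domains with re-entrant corners we obtain only the polynomial bound. For variable $a$ and $\kappa\geq\pi c_{\min}\sqrt{a_{\min}}$, (R1) remains a hypothesis. We do not claim that (R2) is necessary at band crossings.
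\end{enumerate}

\section{The Dirichlet Problem}\label{sec:dirichlet}

For Theorem \ref{thm:dirichlet} we need boundary terms with a sign. To obtain them we use homogenization near $\Sigma$ and keep the exact dispersion relation in the interior.

In this section $\kappa_*=0$ and $p$ is as in Lemma \ref{lem:curved}. The function $v\in H^1_0(\cO)$ solves \eqref{scaled}, and both $v$ and $f$ are extended by zero. Thus $v=R_{\cO}(2v+f)$. Let $\hat L=-\dv\hat a\nabla$, and define $\hat R$ and $\hat R_{\cO}$ accordingly. They also satisfy (Q3). We write $o(1)$ for quantities which tend to zero with $\kappa$, uniformly in $\omega$, $v$ and $f$. Put
\[
\cN=\|w^{-p}v\|+\|f\|.
\]
The letter $\cS$ denotes any quantity of the form $o(1)\cN+C(\|f\|\cN)^{1/2}$. For every $\sigma>0$,
\begin{equation}\label{young}
\cS^2+\cN\cS\leq(\sigma+o(1))\cN^2+C_\sigma\|f\|^2.
\end{equation}

\subsection{Comparison with a Dispersive Effective Equation}

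\begin{lemma}\label{lem:comparison}
There are a real symbol $E$ with $\|E\|_\infty+\|\nabla E\|_\infty=o(1)$ and a quasi-local operator $A$ with the following properties. The functions $\psi=Av$ and $W=\hat R_{\cO}\psi$ satisfy
\begin{gather}
\|\psi-2v\|+\|W-v\|\leq o(1)\|v\|+C\|f\|,\label{compa}\\
(\hat L-1+E(D))W=F_0+F_1\ \text{ in }\cO,\qquad\|F_0\|\leq C\|f\|,\quad\|w^pF_1\|\leq\cS,\label{compb}\\
\|Pv\|\leq C\|\nabla W\|_\Sigma+\cS.\label{compc}
\end{gather}
Here $W\in H^2(\cO)\cap H^1_0(\cO)$, and traces are taken from inside.
\end{lemma}

\begin{proof}
\emph{Step 1: two small operators.} Fix a real $\chi_0\in C_c^\infty(\R^d)$ which equals $1$ near $0$. Define $J$ by \eqref{defJ} for the first band, with $\chi(\xi)=\chi_0(\sqrt\kappa\,\xi)$. As before, $J$ is quasi-local. Since $\Phi(\cdot,k)=1+O(|k|)$ in $L^2(\T^d)$, we have $J^*=\chi(D)\rho_\kappa+O(\sqrt\kappa)$ in operator norm. Write $\rho-1=\dv b$ with $b$ bounded and periodic. Then $(\rho_\kappa-1)\phi=\kappa\dv(b_\kappa\phi)-\kappa b_\kappa\cdot\nabla\phi$. It follows that
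\begin{equation}\label{Jsmall}
\|(J^*-I)\phi\|\leq C\sqrt\kappa\,\|\phi\|_{H^1}.
\end{equation}
So the blocks of $(J^*-I)R_{\cO}$ are $o(1)$.

The same is true for $(R_{\cO}-\hat R_{\cO})R_{\cO}$. To see this, take any sequences $\kappa_j\to0$ and $\omega_j\geq\omega_0$, any unit cubes $Q_j$, and any bounded sequence $\phi_j$ in $H^1(\R^d)$. Translate $Q_j$ to the origin and pass to a subsequence. The domains converge locally to a set $\cO_\infty$. This set is empty, the whole space, a half-space, or a translated dilate of $\Omega$. The functions $\phi_j$, $R_{\cO}\phi_j$ and $\hat R_{\cO}\phi_j$ converge weakly in $H^1$ and strongly in $L^2_{\mathrm{loc}}$. Call the first limit $\phi$. The other two limits belong to $H^1_0(\cO_\infty)$. By the classical homogenization theorem \cite[Ch.~1]{JKO}, both solve $(\hat L+1)y=\phi$ in $\cO_\infty$. So they coincide, which proves the claim.

\emph{Step 2: definition of $W$.} Let $\chi_1\in C_c^\infty(\R^d)$ be real and equal to $1$ on $\supp\chi_0$. Put
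\[
E(\xi)=2\chi_1(\sqrt\kappa\,\xi)\frac{\Lambda_\kappa(\xi)-\Lambda_0(\xi)}{1+\Lambda_\kappa(\xi)},\qquad A=(2-E(D))J^*,\qquad U=J^*v.
\]
Since $\lambda_1(k)-\hat ak\cdot k=O(|k|^3)$, the symbol $E$ and all its derivatives are $O(\sqrt\kappa)$. By construction, $2J^*R=\hat RA$. We apply Step 1 and (Q2) to $v=R_{\cO}(2v+f)$. For $q=0$ and for $q=p$ this gives
\begin{equation}\label{close}
\|w^{-q}(U-v)\|+\|w^{-q}(\psi-2v)\|+\|w^{-q}(W-v+R_{\cO}f)\|\leq o(1)\big(\|w^{-q}v\|+\|f\|\big).
\end{equation}
In particular, \eqref{compa} holds.

\emph{Step 3: localization of the error.} Let $z=(R-R_{\cO})(2v+f)$, so that $Pv=Rf-z$. Applying $J^*$ gives $U=\hat R\psi+J^*Rf-J^*z$. Hence
\begin{equation}\label{defZ}
Z:=W-U+J^*Rf=J^*z-(\hat R-\hat R_{\cO})\psi .
\end{equation}
If $x\notin\cO$ and $x'\in\cO$, then $w(x)$ and $w(x')$ are at most $1+|x-x'|$. Together with (Q3), this shows that for every $N$
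\[
\|w^Nz\|_{H^1}+\|w^N\psi\|_{\R^d\setminus\cO}+\|w^NZ\|\leq C_N\cN.
\]
On the other hand, \eqref{close} gives $\|w^{-p}Z\|\leq o(1)\cN+C\|f\|$ and $\|w^{-p}\psi\|_{\R^d\setminus\cO}\leq o(1)\cN$. Using $\|w^pZ\|^2\leq\|w^{-p}Z\|\|w^{3p}Z\|$, and the same inequality for $\psi$, we conclude that
\[
\|w^pZ\|+\|\psi\|_{\R^d\setminus\cO}\leq\cS.
\]
In $\cO$ we have $(\hat L+1)W=(2-E(D))U$. Therefore
\[
(\hat L-1+E(D))W=(2-E(D))(J^*Rf-Z),
\]
which proves \eqref{compb}.

Finally, $(\hat L+1)(\hat R\psi-W)$ is the sum of $1_{\R^d\setminus\cO}\psi$ and a measure on $\Sigma$ with density bounded by $C|\nabla W|$. So \eqref{defZ} gives $\|J^*z\|\leq C\|\nabla W\|_\Sigma+\cS$. By \eqref{Jsmall}, $\|z-J^*z\|\leq o(1)\cN$. This proves \eqref{compc}.
\end{proof}

\subsection{Estimates of the Boundary Flux}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
Let $X\in C_c^\infty(\R^d;\R^d)$, $Y=X(\cdot/\omega)$ and $B=Y\cdot\nabla+\frac12\dv Y$. The classical Rellich identity for $W$ reads
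\[
2\operatorname{Re}\big((\hat L-1)W,BW\big)_{\cO}=I_X-\int_\Sigma(Y\cdot\mathbf n)\,\hat a\nabla W\cdot\nabla\overline W,
\]
where
\[
I_X=\operatorname{Re}\int_{\cO}\hat a\nabla W\cdot\Big(2\sum_l\partial_l\overline W\,\nabla Y_l+\overline W\,\nabla\dv Y\Big).
\]
The operator $B$ is antisymmetric, so $2\operatorname{Re}(E(D)W,BW)=([E(D),B]W,W)$. Writing $X$ as a Fourier integral, we see that $\|[E(D),Y]\|\leq C\omega^{-1}\|\nabla E\|_\infty$. The dispersive term thus contributes only $o(1)\omega^{-1}\|W\|_{H^1}^2$. By (Q2) and (Q3), $\|W\|_{H^1}\leq C\|v\|$ and $\|w^{-p}BW\|\leq C\cN$. Hence \eqref{compb} gives
\begin{equation}\label{rellich}
\Big|I_X-\int_\Sigma(Y\cdot\mathbf n)\,\hat a\nabla W\cdot\nabla\overline W\Big|\leq o(1)\omega^{-1}\|v\|^2+C\|f\|\|v\|+\cN\cS.
\end{equation}

\emph{Proof of \eqref{direct}.} Choose $X$ with $X\cdot\mathbf n\geq1$ on $\Gamma$. We have $|I_X|\leq C\omega^{-1}\|v\|^2$, so \eqref{rellich} bounds $\|\nabla W\|_\Sigma^2$. Combine this with \eqref{layer}, \eqref{compc} and \eqref{young}. For small $\kappa$ we obtain
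\begin{equation}\label{layerD}
\cN^2\leq C\big(\omega^{-1}\|v\|^2+\omega\|f\|^2\big).
\end{equation}

To pass from the layer to the boundary we use two estimates of Avellaneda and Lin \cite{AL}. They hold for H\"older continuous periodic $a$ in a bounded $C^{1,\alpha}$ domain $\cO'$, uniformly in $\kappa$. First, the Poisson kernel of $\dv a_\kappa\nabla$ is bounded by $C\dist(x,\partial\cO')|x-x'|^{-d}$. Second, a solution of the homogeneous equation which vanishes on an open part of the boundary is locally Lipschitz up to that part, with a bound in terms of its $L^2$ norm.

Cover $\Sigma$ by boundary portions of uniformly $C^{1,1}$ subdomains $\cO'\subset\cO$ of fixed size and bounded overlap. In each of them write $v=v_1+v_2$, where $v_1\in H^1_0(\cO')$ and $\dv a_\kappa\nabla v_2=0$. The first estimate and Schur's test bound the flux of $v_1$ in $L^2(\partial\cO')$ by $C\|v+f\|_{\cO'}$. The second estimate gives the bound $C(\|v\|_{\cO'}+\|f\|_{\cO'})$ for the flux of $v_2$ on the portion of $\Sigma$. Summation yields
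\begin{equation}\label{smallscale}
\|h\|_\Sigma\leq C\cN.
\end{equation}
In the original variables, \eqref{layerD} and \eqref{smallscale} give \eqref{direct}.

\emph{Proof of \eqref{inverse}.} Choose $X=x-x_0$ near $\overline\Omega$. By \eqref{compa}, for small $\kappa$,
\[
\omega I_X=2\int_{\cO}\hat a\nabla W\cdot\nabla\overline W=2\operatorname{Re}(\psi-W,W)\geq\|v\|^2-C\|f\|^2.
\]
We insert this into \eqref{rellich} and use \eqref{young} and \eqref{layerD}, with $\sigma$ and $\kappa$ small. This gives
\begin{equation}\label{partial}
\|v\|\leq C\big(\omega^{1/2}\|\nabla W\|_{\omega\Gamma_+}+\omega\|f\|\big).
\end{equation}
Let $\varphi_0\in C_c^\infty(\R^d)$ equal $1$ near $\overline{\Gamma_+}$, with $\Gamma\cap\supp\varphi_0\subset\Gamma_0$. Put $\varphi=\varphi_0(\cdot/\omega)$. By local $H^2$ regularity, the map $v\mapsto\nabla W|_\Sigma$ has rapidly decaying blocks. Apply \eqref{layer} to $\varphi v$ and note that $\|[P,\varphi]\|\leq C\omega^{-1}$. We find
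\[
\|\nabla W\|_{\omega\Gamma_+}\leq C\big(\|w^{-p}\varphi v\|+\omega^{-1}\|v\|\big)\leq C\big(\|\varphi Pv\|+\omega^{-1}\|v\|\big).
\]
In \eqref{green} only the integral over $\Sigma$ remains. The distance between $\supp\varphi$ and $\Sigma\setminus\omega\Gamma_0$ is at least $\omega/C$. So (Q3) gives
\[
\|\varphi Pv\|\leq C\big(\|f\|+\|h\|_{\omega\Gamma_0}+\omega^{-1}\|h\|_\Sigma\big).
\]
Together with \eqref{smallscale} and \eqref{partial}, these bounds imply
\[
\|v\|\leq C\big(\omega^{1/2}\|h\|_{\omega\Gamma_0}+\omega\|f\|+\omega^{-1/2}\|v\|\big).
\]
This proves \eqref{inverse} for all $\omega$ above some fixed $\omega_*$.

Suppose that \eqref{inverse} fails on $[\omega_0,\omega_*]$ for every choice of $C$ and $\kappa_0$. Then there are $\eps_j\to0$ and solutions with $\|u_j\|_{\cH}=1$ whose right-hand sides in \eqref{inverse} tend to zero. A weak limit $u\in H^1_0(\Omega)$ solves a homogenized Helmholtz equation and has zero Cauchy data on $\Gamma_0$. Its extension by zero across $\Gamma_0$ is analytic, so $u=0$. Hence $\|u_j\|\to0$. The equation then gives $\|\nabla u_j\|\to0$, a contradiction.
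\end{proof}

\subsection{The Wave Equation}

\begin{proof}[Proof of Corollary \ref{cor:wave}]
We follow the passage from resolvent estimates to observability in \cite{BZ}. By Friedrichs' inequality we can fix $\omega_0$ so that $\omega_j\geq2\omega_0$ for all $j$ and $\eps$. In (i) take $\kappa_1=\delta=\kappa_0/2$. In (ii) take $\Gamma_0=\Gamma$, and $\delta$ from Theorem \ref{thm:main}.

Let $0\neq\zeta\in C_c^\infty(0,1)$, $T\geq1$ and $z=\zeta(t/T)y$. The Fourier transform $\hat z(\tau)$ in time belongs to $V_\eps(K)$. It solves
\[
(-c_\eps^2\dv a_\eps\nabla-\tau^2)\hat z=\hat F,\qquad F=2T^{-1}\zeta'(t/T)y_t+T^{-2}\zeta''(t/T)y.
\]
We claim that for all real $\tau$
\[
\|\nabla\hat z\|+|\tau|\|\hat z\|\leq C\big(\|\hat F\|+\|\partial_\nu\hat z\|_{\Gamma_0}\big).
\]
If $|\tau|\geq\omega_0$ and $\dist(\eps|\tau|,K)\leq\delta$, this is \eqref{inverse} or \eqref{main}. Otherwise $|\omega_j-|\tau||\geq\min\{\omega_0,\delta\}$ for all frequencies which occur in $\hat z$, and the claim follows from the eigenfunction expansion. By Plancherel's formula and conservation of energy,
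\[
T\mathcal E\leq CT^{-1}\mathcal E+C\int_0^T\|\partial_\nu y\|_{\Gamma_0}^2\,dt.
\]
For large $T$ this gives the lower bounds in (i) and (ii).

For the upper bound in (i), take $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. We may assume $V_\eps(K)\neq\{0\}$. Apply \eqref{direct} to $\hat z(\tau)$, where $\omega$ is the point of $[\omega_0,\kappa_0/\eps]$ closest to $|\tau|$. Then $|\omega_j^2-\omega^2|\leq|\omega_j^2-\tau^2|$ for all frequencies which occur. Hence
\[
\|\partial_\nu\hat z\|_\Gamma\leq C\big(\|\nabla\hat z\|+|\tau|\|\hat z\|+\|\hat F\|\big),
\]
and Plancherel's formula completes the proof.
\end{proof}

\section{Proof of the Criterion for Regular Frequencies}\label{sec:regular}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
(i) This is the stratification argument of \cite{GN}. For $r\geq1$ let
\[
Z_r=\{(k,\lambda)\in[-\pi,\pi]^d\times[0,\kappa_1^2]:\dim\ker(L(k)-\lambda)=r\}.
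\]
Only finitely many of these sets are nonempty. Locally they are described by the minors of the analytic matrices $\Lambda(k)-\lambda$ from the proof of Lemma \ref{lem:charts}. So they are bounded semianalytic sets, and each is a finite union of semianalytic submanifolds \cite{BM}. The critical values of the function $\lambda$ on these manifolds form a bounded subanalytic subset of $\R$. This set has measure zero by Sard's theorem, and is therefore finite.

Suppose that $\kappa^2$ is not a critical value and that $(k_0,\kappa^2)\in Z_r$. The manifold through this point has a tangent vector $(\theta,1)$. On this manifold, near the point, the $r\times r$ matrix $\Lambda(k)$ equals $\lambda I$. Hence $\theta\cdot\nabla\Lambda(k_0)=I$, which gives (R2).

(ii) Comparison with the Laplacian gives $\lambda_1(k)\geq a_{\min}c_{\min}^2\dist(k,2\pi\Z^d)^2$. For $\kappa<\pi c_{\min}\sqrt{a_{\min}}$, the set $\cF_\kappa$ therefore lies in a union of separated balls and contains no line.

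For $a=I$ we use the argument of Thomas \cite{Thomas}. Suppose that $\cF_\kappa$ contains a line. This set is closed and $2\pi\Z^d$-periodic. By Kronecker's theorem it also contains a line $k+\R e$ with $0\neq e\in\Z^d$, and we may assume $k\cdot e=\pi$. By the analytic Fredholm theorem, $(D+k+\ii te)^2-\kappa^2\rho$ has a nontrivial kernel on $\T^d$ for every $t>0$. But for $j\in\Z^d$,
\[
|\operatorname{Im}(2\pi j+k+\ii te)^2|=2\pi t\,|2j\cdot e+1|\geq2\pi t.
\]
So this operator is invertible as soon as $2\pi t>\kappa^2\|\rho\|_\infty$, a contradiction.
\end{proof}

\appendix

\section{Some Basic Facts on Quasi-Local Operators}

On the block $1_iA1_l$, commutation with $x_j$ acts as multiplication by $i_j-l_j$ plus a map of norm at most $2$. Together with Schur's test, this gives the equivalence in (Q1). The remaining statements of (Q1) follow from the Leibniz rule for commutators.

The weight in (Q2) satisfies $\mu(x)\leq(1+|x-x'|)\mu(x')$. So (Q2) also follows from Schur's test, with dominated convergence for the last assertion.

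For (Q3), let $\varphi$ be bounded and Lipschitz, with $\|\nabla\varphi\|_\infty$ small in terms of the bounds for $a$ and $c$. Let $y=R\psi$ or $y=R_{\cO}\psi$. Testing the equation with $e^{2\varphi}y$ gives the Combes--Thomas estimate $\|e^\varphi y\|_{H^1}\leq C\|e^\varphi\psi\|$. Hence the blocks of the four operators decay exponentially.

If $\psi$ vanishes outside $\cO$, then $z=(R-R_{\cO})\psi$ solves $(L+1)z=0$ in $\R^d\setminus\Sigma$. Test this equation with $e^{2\varphi}\eta^2z$, where $\eta=\min\{1,\dist(\cdot,\Sigma)\}$ and $\varphi=\sigma\min\{w,n\}$ with $\sigma>0$ small. Letting $n\to\infty$ and using (Q2), we obtain
\[
\|e^{\sigma w}z\|_{H^1}\leq C\|z\|_{H^1(\{w<2\})}\leq C_p\|w^{-p}\psi\|.
\]

\end{document}
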